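# A Taylor tower for the IA-automorphism groups of free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a convergent tower for the suspension spectrum of $B\mathrm{IA}_\infty$ and identify all of its layers. The layers are indexed by forests. They are built from traceless tensors and from the fibre of the unit map of $K(\mathbb Z)$. The result is integral and holds in all degrees.

We use the tower to calculate $H_k(\mathrm{IA}_n;\mathbb Z_{(p)})$, up to filtration, for $k\le 2p-4$ and $n\gg k$. We also show that the stable homology of $\mathrm{IA}_n$ has torsion of every prime order, beginning with $2$-torsion in $H_2$.

## 1. Introduction

Let $F_n$ be the free group of rank $n$, and let $\mathrm{IA}_n$ be the kernel of $\mathrm{Aut}(F_n)\to GL_n(\mathbb Z)$. A main reason for studying polynomial functors on free groups is that they compute the stable homology of $\mathrm{Aut}(F_n)$ with twisted coefficients [DV15, Dj19, Ve18]. Arone [Ar25] showed that Goodwillie calculus makes the torsion in such calculations accessible. In this paper we treat the coefficients $\mathbb Z[GL_n(\mathbb Z)]$, which are not polynomial. In other words, we study the integral homology of $\mathrm{IA}_n$ for large $n$.

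The group $H_1(\mathrm{IA}_n)\cong\mathrm{Hom}(\mathbb Z^n,\Lambda^2\mathbb Z^n)$ was calculated by Cohen–Pakianathan, Farb and Kawazumi [Kaw05]. For $H_2$ there are generators [DP17] and a central stability theorem [MPW19]. Rationally, Habiro–Katada [HK22] and Lindell [Li24] determined the stable cohomology under the assumption that it is finite-dimensional and algebraic. Gaifullin [Gai26] proved the analogous assumption for Torelli groups of surfaces.

The first half of the paper describes $\Sigma^\infty_+B\mathrm{IA}_\infty$, where $\mathrm{IA}_\infty=\bigcup_n\mathrm{IA}_n$. The second half consists of calculations. The description has three ingredients.

First, let $\mathcal F$ be the homotopy fibre of $B\mathrm{Aut}(F_\infty)^+\to BGL_\infty(\mathbb Z)^+$. By Galatius's theorem [Gal11], this is the infinite loop space of the fibre of the unit map $\mathbb S\to K(\mathbb Z)$. It is simply connected.

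Second, let $V=\bigoplus_{i\ge1}\mathbb Ze_i$ and $V^*=\bigoplus_{i\geq 1}\mathbb Ze_i^*$. Put $T^{a,b}=V^{\otimes a}\otimes V^{*\otimes b}$. Let $T^{a,b}_\circ$ be the subgroup of *traceless* tensors, those killed by all $ab$ contractions. Regarding $V$ and $V^*$ as Eilenberg–Mac Lane spectra, we can form $\mathbb T^{a,b}=V^{\wedge a}\wedge V^{*\wedge b}$. This spectrum also has a traceless part $\mathbb T_\circ^{a,b}$, defined in Section 5, whose homotopy groups are the joint kernel of the contractions.

Third, a *forest* $x$ of type $(a,b)$ is a partition of a set of $a$ *inputs* and $b$ *outputs* into blocks, called *trees*. Each tree has at least one input and at most one output. The *size* of $x$ is $|x|=a+b$, and its *weight* is $w(x)=a-b$. We write $c_k$ for the tree with $k$ inputs and an output, and $o_k$ for the tree with $k$ inputs and no output. The tree $c_1$ is called a *strand*, and a forest without strands is *reduced*.

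Let $J$ be the fibre of the multiplication $\mathbb Z\wedge\mathbb Z\to\mathbb Z$. For a forest $x$ of type $(a,b)$ with $u$ strands, define
$$D(x)=\Big(S^{a-b}\wedge\mathbb T^{a,b}_\circ\wedge_{(\mathbb Z\wedge\mathbb Z)^{\wedge u}}J^{\wedge u}\Big)_{h\mathrm{Aut}(x)} .$$
Here $S^{a-b}$ is the sphere of the virtual permutation representation, and each copy of $\mathbb Z\wedge\mathbb Z$ acts on the two factors belonging to a strand.

**Theorem 1.** *There is a tower of spectra $\cdots\to\mathsf P_1\to\mathsf P_0\to\mathsf P_{-1}=0$ under $\Sigma^\infty_+B\mathrm{IA}_\infty$ with the following properties.*

1. *The fibre of $\mathsf P_d\to\mathsf P_{d-1}$ is*
$$\Sigma^\infty_+\mathcal F\wedge\bigvee_{|x|=d}D(x),$$
*where $x$ ranges over the isomorphism classes of forests of size $d$.*
2. *The fibre of $\Sigma^\infty_+B\mathrm{IA}_\infty\to\mathsf P_d$ is $\lceil (d+1)/3\rceil$-connective.*

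The tower is equivariant, in the sense explained in Section 2. It gives a strongly convergent spectral sequence for every connective homology theory, with finitely many forests contributing to each degree.

Convergence depends on the following analogue of Gaifullin's theorem, which also lets us pass from $\mathrm{IA}_\infty$ to $\mathrm{IA}_n$.

**Theorem 2.** *For every $k$ there is an $n_0$ such that the groups $H_k(\mathrm{IA}_n;\mathbb Z)$, $n\ge n_0$, form a finitely generated FI-module.*

### Idea of proof of the main theorem

The spectrum $\Sigma^\infty_+B\mathrm{IA}_\infty$ is not a functor of the pair $(V,V^*)$. It only carries an action of $SL_\infty(\mathbb Z)$. We show that an action is enough to define derivatives and a Taylor tower, provided that tensors are replaced by traceless tensors (Theorem 7.3). The derivatives are stable homology groups with twisted coefficients. We calculate them from the theorem of Galatius, in the form with a background space due to Randal-Williams [RW18].

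Recovering the homology of a Torelli group from twisted stable homology is the strategy used rationally in [KRW20, HK22, Li24]. For congruence subgroups, the appearance of a fibre in $K$-theory is due to Calegari [Ca15], and Randal-Williams [RW22] calculated mod $p$ cohomology in degrees below $p$. The tower takes the place of the semisimple representation theory used in the rational arguments.

### 1.1. Applications to homology

For a reduced forest $x$ of type $(a,b)$, let $\mathrm{sgn}$ be the sign character of $\mathrm{Aut}(x)\subset\Sigma_{a+b}$. Put
$$W^x=(T_\circ^{a,b}\otimes\mathrm{sgn})^{\mathrm{Aut}(x)},\qquad W_t=\bigoplus_{x\text{ reduced},\ w(x)=t}W^x .$$
Define $W_*(n)$ in the same way, with $\mathbb Z^n$ in place of $V$. It is an integral form of the representation introduced by Katada [Kat22].

**Theorem 3.** *Let $p$ be an odd prime, let $k\le 2p-4$, and let $n$ be large. Then $H_k(\mathrm{IA}_n;\mathbb Z_{(p)})$ has a finite filtration by $GL_n(\mathbb Z)$-submodules whose associated graded module is the degree $k$ part of*
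$$H_*(\mathcal F;\mathbb Z_{(p)})\otimes W_*(n)\ \oplus\bigoplus_{j\ge p,\ j\text{ odd}}\Sigma^j\,H_*(\mathcal F;\mathbb F_p)\otimes\mathbb Z^n\otimes W_*(n).$$

Rationally, $H^*(\mathcal F)$ is polynomial on classes of degrees $4,8,12,\dots$, so this agrees with the prediction of [HK22].

**Theorem 4.** *Let $n$ be large compared with $k$.*

1. *Let $p$ be a prime. Then $H_k(\mathrm{IA}_n;\mathbb Z)$ has an element of order $p$ whenever $k\ge p$, if $p\neq 3$, and whenever $k\ge4$, if $p=3$.*
2. *If $p$ is odd and regular, there is no $p$-torsion for $k<p$. If moreover $p\geq5$, the $p$-primary torsion subgroup of $H_p(\mathrm{IA}_n;\mathbb Z)$ is $(\mathbb Z/p)^n$.*
3. *The group $H_2(\mathrm{IA}_n;\mathbb Z)$ is the sum of a free abelian group of the same rank as $W_2(n)$ and a finite $2$-group which needs at least $n(n-1)(n-2)/2$ generators.*

Irregular primes can appear earlier. For example, $H_{21}(\mathrm{IA}_n;\mathbb Z)$ has $691$-torsion (Example 10.1).

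We do not determine the attaching maps of the tower in general, nor the exact $2$-torsion in $H_2$. Our bounds on $n$ are not effective.

### Organization of the paper

Section 2 fixes conventions. Sections 3 and 4 treat polynomial modules and prove Theorem 2. In Section 5 we construct the spectra of traceless tensors, and in Section 6 we calculate the derivatives of $\Sigma^\infty_+B\mathrm{IA}_\infty$. Theorem 1 is proved in Section 7. Section 8 calculates the homology of the layers, and Sections 9 and 10 prove Theorems 3 and 4.

# Part 1. Theory

## 2. Preliminaries and conventions

Limits and colimits of spaces and spectra are $\infty$-categorical. We write $\wedge$ for the smash product and $\otimes$ for the tensor product over $\mathbb Z$. A $\mathbb Z$-module spectrum is *connected* if it is $1$-connective. Homology has integer coefficients unless stated otherwise. The letter $A$ denotes an abelian group with trivial action.

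Put $\mathrm{Aut}(F_\infty)=\bigcup_n\mathrm{Aut}(F_n)$ and $\Gamma=SL_\infty(\mathbb Z)$. Let $\mathrm{SAut}\subset\mathrm{Aut}(F_\infty)$ be the preimage of $\Gamma$. Let $\Gamma_{>n}$ be the special linear group on the coordinates $i>n$. For $v\in V$ and $f\in V^*$ with $f(v)=0$, let $t_{v,f}$ be the transvection $z\mapsto z+f(z)v$.

Let $\mathcal A$ be the fibre of $B\Gamma\to B\Gamma^+$. It is acyclic, and $\pi_1\mathcal A$ surjects onto $\Gamma$. A *local system* is a functor $C$ from $\mathcal A$ to spaces or spectra, and $C_{h\mathcal A}$ denotes its colimit. If $C$ is a $j$-connective local system of spectra, then $C_{h\mathcal A}$ is $j$-connective, and its $\pi_j$ is the group of coinvariants of $\pi_jC$.

The fibration $B\mathrm{SAut}\to B\Gamma$ pulls back to a local system $\mathcal I$ with fibre $B\mathrm{IA}_\infty$. The tower of Theorem 1 will be a tower of local systems under $\Sigma^\infty_+\mathcal I$.

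We often use the *comparison principle*. Suppose that a map of spaces over a connected base is a homology equivalence, and that the fundamental group of the base acts trivially on the homology of both fibres. Then the map of fibres is a homology equivalence. To see this, consider the lowest nonzero row of the relative Serre spectral sequence.

**Lemma 2.1.** *Let $E_i\to B$, $0\le i\le k$, be fibrations with connected fibres, each with two sections $s_i^0,s_i^1$. For $S\subset\{0,\dots,k\}$, let $s_S$ be the section of $E_0\times_B\cdots\times_BE_k$ that uses $s_i^1$ exactly when $i\in S$. Then $\sum_S(-1)^{|S|}(s_S)_*=0$ on $H_k(B)$.*

*Proof.* Take chains fibrewise. The difference $s^0_i-s_i^1$ maps the constant system $\mathbb Z$ to the reduced chains of the fibres of $E_i$, which are $1$-connective. The alternating sum is the tensor product of these differences. It therefore factors through a $(k+1)$-connective system on $B$. ∎

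## 3. Polynomial modules

In this section we show that polynomial representations of $\Gamma$ are built from submodules of tensor modules. This is a variant of the classification of weakly polynomial functors by Djament and Vespa [DV19].

**Definition 3.1.** A $\Gamma$-module $M$ is *smooth* if each element is fixed by some $\Gamma_{>n}$. It has *degree at most $d$* if $\theta_{d+1}M=0$, where
$$\theta_d=\prod_{i=1}^d\big(t_{e_{2i-1},e_{2i}^*}-1\big).$$
A $\pi_1\mathcal A$-module is *polynomial* if it has a finite filtration whose quotients are smooth $\Gamma$-modules of finite degree.

Polynomial modules are closed under subquotients and extensions. The action on a smooth module extends naturally to $GL_\infty(\mathbb Z)$, by correcting the determinant in a distant coordinate.

Suppose $M$ has degree at most $d$, and $g_0,\dots,g_d$ lie in the special linear groups of disjoint blocks of coordinates, or of a $\Gamma$-translate of such blocks. Then $\prod_j(g_j-1)$ kills $M$. Indeed, $g_j-1$ lies in the left ideal generated by the elements $t-1$, with $t$ an elementary transvection of the $j$-th block.

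**Lemma 3.2.** *The module $T^{a,b}\otimes A$ has degree at most $a+b$. It has no nonzero submodule of smaller degree.*

*Proof.* A monomial involves at most $a+b$ coordinates, which gives the first claim. Given a nonzero tensor, choose a monomial that occurs in it. For each factor of this monomial apply $t-1$, where $t$ is the elementary transvection that adds a new basis vector or covector to that factor. Use a different new coordinate each time. The result is nonzero, and each of its monomials involves all $a+b$ new coordinates. Repeating the operation again gives a nonzero result, and the second operation is conjugate to $\theta_{a+b}$. ∎

**Proposition 3.3.** *A smooth module of finite degree has a finite filtration whose quotients embed in modules of the form $T^{a,b}\otimes A$.*

*Proof.* We use induction on the degree $d$ of $M$. Put $r=2d$ and $\Omega=V^r\times V^{*r}$. An element of $\Omega$ is a pair of maps $v\colon\mathbb Z^r\to V$ and $f\colon V\to\mathbb Z^r$. Call it a *frame* if $fv=\mathrm{id}$. The set of frames is $\Gamma/\Gamma_{>r}$.

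The group $\Gamma_{>r}$ commutes with $\theta_d$ and fixes $A=\theta_dM$. So each $m\in M$ defines an $A$-valued function on frames by $\beta_m(g)=\theta_dg^{-1}m$. The map $m\mapsto\beta_m$ is equivariant, and its kernel has degree less than $d$. It remains to treat the image.

Suppose $\Gamma_{>n}$ fixes $m$. Call the first $n$ coordinates of an element of $\Omega$ its *head*, and the others its *tail*. Call a frame *generic* if the tail of $v$ is split injective and the tail of $f$ is surjective. Every head occurs in a generic frame. Two generic frames with the same head differ by an element of $\Gamma_{>n}$: make the tail of $v$ standard, and then normalize the tail of $f$ by column operations that fix $v$. Hence there is a function $\bar\beta_m$ on $\Omega$ that depends only on the head and agrees with $\beta_m$ on generic frames.

Let $\omega$ be any frame and let $\omega_0,\dots,\omega_d\in\Omega$. Choose $N\geq n$ such that they involve only the first $N$ coordinates. Choose $d+1$ new copies of $\mathbb Z^N$. Let $\iota_j\colon\mathbb Z^N\to V$ be the standard inclusion plus the inclusion of the $j$-th copy. Let $\pi_j\colon V\to\mathbb Z^N$ be the standard projection minus the projections to all copies except the $j$-th. Then $\pi_i\iota_j=\delta_{ij}$. We obtain $d+1$ disjoint blocks, and the component of $\omega$ in each block is a copy of $\omega$.

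Enlarge each block by further new coordinates of its own. In the special linear group of the $j$-th enlarged block, choose $g_j$ carrying the copy of $\omega$ to a frame that equals the copy of $\omega+\omega_j$ on $\iota_j\mathbb Z^N$ and is generic in the added coordinates. Put $g_S=\prod_{j\in S}g_j$. For $S\neq\emptyset$, the frame $g_S\omega$ is generic and has the same head as $\omega+\sum_{j\in S}\omega_j$. Since $\prod_j(g_j^{-1}-1)m=0$, we get
$$\beta_m(\omega)+\sum_{S\ne\emptyset}(-1)^{|S|}\,\bar\beta_m\Big(\omega+\sum_{j\in S}\omega_j\Big)=0 .$$
Taking all $\omega_j=0$ shows that $\bar\beta_m=\beta_m$ on all frames. Thus $\bar\beta_m$ is independent of $n$ and equivariant in $m$. The general case shows that $\bar\beta_m$ is a polynomial function of degree at most $d$.

Filter these functions by their degree. The $e$-th difference embeds the $e$-th quotient in the module of multiadditive functions $\Omega^e\to A$ that depend on finitely many coordinates. This module is a finite sum of modules $T^{a,b}\otimes A$. ∎

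## 4. From IA-automorphisms to polynomial modules

In this section we prove Theorem 2. The module $H_k(\mathrm{IA}_\infty)$ is smooth, because $\Gamma_{>n}$ fixes the image of $H_k(\mathrm{IA}_n)$. Fix a class $z$ in this image. In the next two lemmas, the $y_j$ are distinct basis elements of $F_\infty$ outside $F_n$. We use the same names for their homology classes.

**Lemma 4.1.** *For all $v_0,\dots,v_k\in\mathbb Z^n$, we have $\prod_{j=0}^k(t_{v_j,y_j^*}-1)z=0$.*

*Proof.* Lift $t_{v_j,y_j^*}$ to the automorphism $y_j\mapsto w_jy_j$, with $w_j\in F_n$. It conjugates $\varphi\in\mathrm{IA}_n$ to the extension of $\varphi$ by $y_j\mapsto\varphi(w_j)^{-1}w_jy_j$. The extensions of elements of $\mathrm{IA}_n$ by $y_j\mapsto cy_j$, with $c\in[F_n,F_n]$, form a group surjecting onto $\mathrm{IA}_n$. The standard inclusion and its conjugate are two sections. Apply Lemma 2.1 to the classifying spaces. ∎

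The opposite transvections need more work. As in [Gai26], we obtain nilpotence from the spectral sequence of an action whose stabilizers are normalized by twists.

**Lemma 4.2.** *There is an $N$ such that $\prod_{j=1}^N(t_{y_j,f_j}-1)z=0$ for all $f_1,\dots,f_N\in(\mathbb Z^n)^*$.*

*Proof.* Write $F_\infty=F_n*B$, and divide the basis of $B$ into two infinite families $y_1,y_2,\dots$ and $u_1,u_2,\dots$. Let $\Pi\subset\Gamma$ be the abelian group generated by the $t_{y_j,f}$ with $f\in(\mathbb Z^n)^*$. For a subset $L\subset(\mathbb Z^n)^*$, let $I(L)\subset\mathbb Z[\Pi]$ be the ideal generated by the $t_{y_j,f}-1$ with $f\in L$. Put $I=I((\mathbb Z^n)^*)$. We will show that a power of $I$ kills $z$.

Let $\mathcal H$ be the group of automorphisms that fix every $y_j$ and act on $V$ by an element of $\Pi$. Put $\mathcal H_0=\mathcal H\cap\mathrm{IA}_\infty$, so that $\mathcal H/\mathcal H_0=\Pi$.

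A *splitting* of a free group is an action on a tree with trivial edge stabilizers and finitely many edge orbits, together with a vertex $o$ whose orbit spans the tree. Splittings form a poset under collapse. An oriented edge $h$ defines a homomorphism $g_h$ to $\mathbb Z$, which counts the signed crossings of the orbit of $h$.

*Step 1.* Take a splitting of $F_n$ with an edge $h$ leaving $o$, such that $g_h\ne0$. Add $B$ as a free factor to the stabilizer of $o$. This gives a splitting $\sigma$ of $F_\infty$. Let $G$ be the new stabilizer of $o$. Let $\Lambda\subset\mathcal H_0$ be the stabilizer of $\sigma$ and of a given set of its collapses.

For $c\in G$, let $D_{h,c}$ be the twist that replaces $h$ by $ch$ and is the identity on the rest of the graph of groups. The twist $D_{h,y_j}$ lies in $\mathcal H$, lifts $t_{y_j,g_h}$, and normalizes $\Lambda$. We claim that
$$I(g_h)^{q+1}H_q(\Lambda)=0.\tag{4.1}$$

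The quotient graph has an embedded cycle through the image of $h$, and this cycle leaves the base vertex only once. So every edge leaving $o$ with class $g_h$ lies in $Gh$. Thus for $\varphi\in\Lambda$ we can write $\varphi(h)=c(\varphi)h$, and $c(\varphi\psi)=\varphi(c(\psi))c(\varphi)$. The homology class of $c(\varphi)$ defines a homomorphism $\Lambda\to V$, which is invariant under conjugation by $D_{h,y_j}$. Let $\Lambda_0$ be its kernel. By the Hochschild–Serre spectral sequence, (4.1) follows once we know that $D_{h,y_j}$ acts trivially on $H_*(\Lambda_0)$.

Suppose a subgroup of $\Lambda_0$ fixes an edge $ah$, with $a\in G$. Then it commutes with $D_{ah,y_j}=D_{h,a^{-1}y_ja}$. This twist differs from $D_{h,y_j}$ by an element of $\Lambda_0$. So $D_{h,y_j}$ fixes all classes coming from such a subgroup.

These classes generate $H_q(\Lambda_0)$. Indeed, any class comes from the subgroup $\Lambda'$ of elements that do not involve certain $q+1$ letters $u_i$. Let $G'$ be the part of $G$ that does not involve these letters. The extensions of elements of $\Lambda'$ by $u_i\mapsto a_iu_i$, with $a_i\in[G',G']$, lie in $\Lambda_0$. For each $i$ there are two sections, $a_i=1$ and $a_i=c(\varphi)$, and the second fixes the edge $u_i^{-1}h$. Lemma 2.1 writes our class as a combination of classes each of which uses the second section at least once. This proves (4.1).

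*Step 2.* Let $L\subset(\mathbb Z^n)^*$ be a proper subgroup. We claim that there are $g_1,\dots,g_s\notin L$ such that $I(g_1)\cdots I(g_s)z=0$.

The spine of the space of marked pointed graphs of rank $n$ is a contractible poset of splittings of $F_n$ [HV98]. In each of these splittings the classes $g_h$ generate $(\mathbb Z^n)^*$. Collapse all edges whose class lies in $L$, and add $B$ to the base vertex group. Some edge leaving $o$ remains, and its class is not in $L$. This defines an $\mathrm{IA}_n$-equivariant map to the poset of splittings of $F_\infty$.

Since the spine is contractible, $z$ comes from the equivariant homology of a subcomplex with finitely many $\mathrm{IA}_n$-orbits of simplices. Let $Z$ be the $\mathcal H$-orbit of the image of this subcomplex. Then $z$ is in the image of the $\Pi$-map $H_k^{\mathcal H_0}(Z)\to H_k(\mathrm{IA}_\infty)$. The source has a finite filtration by subquotients of modules induced from groups $H_q(\Lambda)$ as in Step 1. Since $\Pi$ is abelian, (4.1) holds for the induced modules as well. The claim follows.

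*Step 3.* We show that for every subgroup $L$, the ideal $\mathrm{Ann}(z)+I(L)$ contains a power of $I$. Otherwise, choose a maximal counterexample $L$. It is proper, so Step 2 applies. By maximality, each ideal $\mathrm{Ann}(z)+I(L)+I(g_i)$ contains a power of $I$. The product of these ideals lies in $\mathrm{Ann}(z)+I(L)$, which is a contradiction. Now take $L=0$. ∎

**Proposition 4.3.** *Every element of $H_k(\mathrm{IA}_\infty)$ generates a $\Gamma$-module of finite degree.*

*Proof.* Let $z$ and $N$ be as above. Let $g\in SL_m(\mathbb Z)$, where $m\geq\max(n,2(k+N))$. Lemmas 4.1 and 4.2 hold for $gz$, with $m$ in place of $n$ and the same $N$. To see this, conjugate the transvections by $g$ and split each into a transvection of the original kind and one in $\Gamma_{>n}$. All these factors commute, and those in $\Gamma_{>n}$ fix $z$.

The transvection $t_{e_{2i-1},e_{2i}^*}$ is the commutator of $l_i=t_{e_{2i-1},y_i^*}$ and $r_i=t_{y_i,e_{2i}^*}$, where $y_i$ is a new coordinate. Therefore $\theta_{k+N}$ lies in the left ideal generated by the products
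$$\prod_{i\in S}(l_i-1)\prod_{i\notin S}(r_i-1).$$
The factors of each product commute. There are at least $k+1$ of the first kind or at least $N$ of the second. So $\theta_{k+N}gz=0$. ∎

The groups $H_k(\mathrm{IA}_n)$ form a $\mathrm{VIC}(\mathbb Z)$-module. This means a sequence of $GL_n(\mathbb Z)$-modules $M_n$ with equivariant maps $M_n\to M_{n+1}$, such that the complementary block $GL_m(\mathbb Z)$ fixes the image of $M_n$ in $M_{n+m}$. Call such a module *small* if it becomes a finitely generated FI-module after discarding finitely many terms. Small modules are closed under subquotients and extensions [CEFN14].

The central stability homology $\widetilde H_i(M)_n$, $i\geq-1$, is the homology of a natural complex with terms $\mathrm{Ind}_{GL_{n-i-1}}^{GL_n}M_{n-i-1}$. We use two results from [MPW19, §§3–4].

* If $M$ has finite polynomial degree in large ranks, and in particular if $M$ is small, then $\widetilde H_i(M)_n=0$ for $n\gg i$.
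* There is a spectral sequence with $E^2_{i,j}=\widetilde H_i(H_j(\mathrm{IA}))_n$ that converges to zero for $n\gg i+j$.

*Proof of Theorem 2.* Call $M$ *tame* if, for all large $n$, the $GL_n(\mathbb Z)$-module $M_n$ is finitely generated and $\widetilde H_{-1}(M)_n=0$. A tame module is generated in large ranks by finitely many elements.

The kernel of a map from a tame module onto a small module $M'$ is tame. It is finitely generated in each large rank because $M_n'$ is a finitely presented $GL_n(\mathbb Z)$-module. Its $\widetilde H_{-1}$ vanishes in large ranks because $\widetilde H_0(M')$ does.

Assume inductively that $H_j(\mathrm{IA})$ is small for $j<k$, and put $M=H_k(\mathrm{IA})$. The two results above give $\widetilde H_{-1}(M)_n=0$ for large $n$. The groups $\mathrm{Aut}(F_n)$ and $GL_n(\mathbb Z)$ are of type $FP_\infty$. So $H_*(\mathrm{IA}_n)$ is the homology of a complex of finitely generated free $\mathbb Z[GL_n(\mathbb Z)]$-modules, and for large $n$ its homology modules below degree $k$ are of type $FP_\infty$. It follows that $M_n$ is finitely generated. Thus $M$ is tame.

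Now $H_k(\mathrm{IA}_\infty)$ is finitely generated over $\Gamma$, so it has finite degree by Proposition 4.3. Pull the filtration of Proposition 3.3 back to $M$. The first quotient is tame and embeds in some $T^{a,b}(n)\otimes A$, where $T^{a,b}(n)$ denotes the tensors on $\mathbb Z^n$. We may therefore take $A$ finitely generated, so this quotient is small. The next term of the filtration is then tame, and we can repeat the argument. We end with a tame module whose colimit is zero, and such a module vanishes in large ranks. Hence $M$ is small. ∎

**Remark 4.4.** The proof shows that $H_k(\mathrm{IA}_\infty)$ is smooth of finite degree. By noetherianity, a small module injects into its colimit in large ranks, and two small modules with isomorphic colimits are isomorphic in large ranks. The same holds over $\mathbb Z_{(p)}$. So finite filtrations of $H_k(\mathrm{IA}_\infty)$, and identifications of their quotients, pass to $H_k(\mathrm{IA}_n)$ for large $n$.

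## 5. Traceless tensors

We define traceless tensors as Goodwillie derivatives [Go03]. This supplies their module structures and symmetries.

Let $\Theta(P,Q)$ be a functor from pairs of connected $\mathbb Z$-modules to spectra. Put
$$\partial_{a,b}\Theta=\operatorname*{colim}_m\ \Sigma^{-m(a+b)}\,\mathrm{cr}_{a,b}\Theta(\Sigma^m\mathbb Z,\dots,\Sigma^m\mathbb Z),$$
where $\mathrm{cr}_{a,b}$ is the cross-effect of order $a$ in $P$ and $b$ in $Q$. This is the value at $(\mathbb Z,\dots,\mathbb Z)$ of the multilinearized cross-effect. It commutes with colimits in $\Theta$, and it is a module over the twisted group ring
$$R=R_{a,b}=\mathbb Z^{\wedge(a+b)}\rtimes(\Sigma_a\times\Sigma_b).$$
We identify left and right $R$-modules, so that $N\wedge_RN'=(N\wedge_{\mathbb Z^{\wedge(a+b)}}N')_{h(\Sigma_a\times\Sigma_b)}$. We call the $P$-variables inputs, the $Q$-variables outputs, and both kinds *legs*. We also write $\partial_S$ for the derivative indexed by a set $S$ of legs.

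We need a standard case of the chain rule (compare [Ch10]). If $E$ is a reduced functor taking $m$-connective modules to $m$-connective spectra, then
$$\partial_S(\Sigma^\infty_+\Omega^\infty E)\simeq\bigvee_{\text{partitions of }S}\ \bigwedge_{\text{blocks }S'}\partial_{S'}E.\tag{5.1}$$
Indeed, $\Sigma^\infty_+\Omega^\infty E$ has a tower with layers $E^{\wedge j}_{h\Sigma_j}$ [AK02]. Its $j$-th remainder is $(j+1)m$-connective, and so is killed by $\partial_S$ when $j\ge|S|$. The $j$-th layer contributes the partitions with $j$ blocks. The diagonal maps $\Sigma^\infty_+\Omega^\infty E\to E^{\wedge j}$ split the resulting filtration.

Consider the $\Gamma$-space
$$U(P,Q)=\Omega^\infty(P\otimes V\ \oplus\ Q\otimes V^*).$$
The pairing of $V$ with $V^*$ gives an invariant map $\mu\colon U(P,Q)\to\Omega^\infty(P\otimes Q)$. Let $U_\circ(P,Q)$ be its fibre. By (5.1), $\partial_{a,b}\Sigma^\infty_+U=\mathbb T^{a,b}$.

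**Definition 5.1.** Put $\mathbb T^{a,b}_\circ=\partial_{a,b}\Sigma^\infty_+U_\circ$. Exchanging the roles of $V$ and $V^*$ defines $\check U$, $\check U_\circ$, $\check{\mathbb T}^{a,b}$ and $\check{\mathbb T}^{a,b}_\circ$.

A *matching* $m$ is a set of disjoint pairs of legs, each consisting of an input and an output. Let $T(m)\cong T^{a-|m|,b-|m|}$ be the tensors on the unmatched legs, and put $\mathbb T(m)=\mathbb Z^{\wedge m}\wedge\mathbb T^{a-|m|,b-|m|}$. For $m\subset m'$ there are contraction maps $T(m)\to T(m')$ and $\mathbb T(m)\to\mathbb T(m')$.

**Proposition 5.2.**

1. *The cofibre of $\mathbb T^{a,b}_\circ\to\mathbb T^{a,b}$ has a finite filtration by $R$-modules, with quotients $\Sigma^{1-s}\bigvee\mathbb T(m_s)$ for $s\geq1$. The sum is over chains $\emptyset\ne m_1\subsetneq\dots\subsetneq m_s$. Each quotient is a functor of the pair $(V,V^*)$ that does not use the pairing and has Eilenberg–Mac Lane degree less than $a+b$.*
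2. *The homotopy and homology groups of $\mathbb T_\circ^{a,b}$ are the joint kernels of the contractions on those of $\mathbb T^{a,b}$. In particular, $\mathbb T_\circ^{a,b}$ is connective, with $\pi_0=T^{a,b}_\circ$.*
3. *There is an exact sequence*
$$0\to T_\circ^{a,b}\to T^{a,b}\to\bigoplus_{\emptyset\neq m_1}T(m_1)\to\bigoplus_{\emptyset\ne m_1\subsetneq m_2}T(m_2)\to\cdots.\tag{5.2}$$
4. *The module $T^{a,b}$ has a filtration with one quotient $T_\circ^{a-|m|,b-|m|}$ for each matching $m$.*

*Proof.* The space $B=\Omega^\infty(P\otimes Q)$ is simply connected. By convergence of the Eilenberg–Moore spectral sequence [Dw74], $\Sigma^\infty_+U_\circ\simeq\mathrm{Tot}\,\Sigma^\infty_+(U\times B^\bullet)$. The $s$-th layer of the Tot tower is $\Sigma^{-s}\Sigma^\infty_+U\wedge B^{\wedge s}$. It is $s(2j-1)$-connective when $P$ and $Q$ are $j$-connective. So $\partial_{a,b}$ commutes with this totalization. Applying (5.1) to the layers proves (1).

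Let $M(m)$ be a homotopy or homology group of $\mathbb T(m)$. The coface induced by $\mu$ is the sum of the contractions, and the other cofaces come from the diagonal and base point of $B$. Hence the first page of the Tot spectral sequence is the standard complex
$$M(\emptyset)\to\bigoplus M(m_1)\to\bigoplus M(m_2)\to\cdots$$
of the diagram $M$. It suffices to show that this complex is exact except at its first term.

Let $M_\circ(m)\subset M(m)$ be the joint kernel of all further contractions. Let $M^i(m')\subset M(m')$ consist of the elements whose contraction along every $m\supset m'$ with $|m|>i$ vanishes. Contraction gives an injection
$$M^i(m')/M^{i-1}(m')\longrightarrow\bigoplus_{m\supset m',\ |m|=i}M_\circ(m).$$
It is also surjective. Given $y\in M_\circ(m)$, insert $e_l\otimes e_l^*$ at each pair of $m\setminus m'$, using distinct indices $l$ that do not occur in $y$. Lift the coefficients by a section of $\mathbb Z\wedge\mathbb Z\to\mathbb Z$. The result contracts to $y$ along $m$, and to zero along every matching not contained in $m$.

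Thus $M$ is filtered by diagrams that are constant on the subsets of some $m$ and zero elsewhere. For $m\ne\emptyset$, the complex of such a diagram is the augmented cochain complex of the contractible poset of nonempty subsets of $m$. This proves (2), (3) and (4). ∎

**Corollary 5.3.** *If $M$ is a nonzero polynomial module, then $M\otimes T_\circ^{a,b}$ has nonzero coinvariants for some $(a,b)$.*

*Proof.* Proposition 3.3 gives a nonzero map $M\to T^{b,a}\otimes A$, hence a nonzero invariant map $M\otimes T^{a,b}\to A$. Now use Proposition 5.2(4) and the right exactness of coinvariants. ∎

## 6. From graphs to forests

**Definition 6.1.** The *derivatives* of a local system of spectra $C$ are the $R_{a,b}$-modules
$$\delta_{a,b}C=(C\wedge\check{\mathbb T}_\circ^{a,b})_{h\mathcal A}.$$

In this section we calculate the derivatives of $\mathbb T_\circ^{a,b}$ and of $\Sigma^\infty_+\mathcal I$. The two calculations begin in the same way.

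Let $\mathcal C$ be either pointed spaces or connective $\mathbb Z$-modules. Let $\mathbf 1$ be $S^0$ or $\mathbb Z$, respectively. Write $|X|$ for the underlying space of $X\in\mathcal C$. Fix $Y\in\mathcal C$ with $|Y|$ simply connected.

Let $\mathcal M_n(Y)$ be the space of maps $X\to Y$, where $X$ is equivalent to a coproduct of $n$ copies of $\Sigma\mathbf 1$ and the lattice $H_1|X|$ is oriented. For a functor $\Theta$ from $\mathcal C$ to spaces, let $\mathcal M_n(Y;\Theta)$ be the space of such maps together with a point of $\Theta(X)$. We drop the index $n$ for the colimit under adding a copy of $\Sigma\mathbf 1$ that maps trivially to $Y$.

**Proposition 6.2.** *If $\Theta$ preserves sifted colimits, then $\mathcal M(Y;\Theta)\to\mathcal M(Y)\times\Theta(Y)$ is a homology equivalence.*

The reduction to finite sets in the proof follows the method of [Ar25]. Joining a marked point to the base point is an idea from [HVW06], used with twisted coefficients in [Li22].

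*Proof.* The functor $\Theta$ is left Kan extended from finite coproducts of $\mathbf 1$ [Lu09, 5.5.8.15]. So it is a colimit of functors $X\mapsto|X|^s$, and we may assume that it is one of them. Let $\mathcal M^s$ be the fibre of $\mathcal M(Y;\Theta)\to|Y|^s$. It classifies maps $X\to Y$ with $s$ points in the homotopy fibre of $|X|\to|Y|$. It suffices to show that forgetting the last point $x_s$ is a homology equivalence $\mathcal M^s\to\mathcal M^{s-1}$. This map has a section, which places $x_s$ at the base point. We show that the section is surjective on homology.

A point of the homotopy fibre is a map $\mathbf 1\to X$ with a nullhomotopy in $Y$. Coning it off gives an object over $Y$ of rank one higher. Coning off the base point is the stabilization map. Coning off $x_s$ provides a canonical path from $x_s$ to the base point in the new homotopy fibre.

The homotopy fibre of $|X|\to|Y|$ is connected. So Lemma 2.1 applies to its two sections over $\mathcal M^s_n$, given by the base point and by $x_s$. Follow the sections $s_S$ of that lemma by coning off all $k+1$ points. For $S=\emptyset$ we get the $(k+1)$-fold stabilization. For $S\ne\emptyset$ we get a map that factors through $\mathcal M^{s-1}$. Hence the stabilization of any class in $H_k(\mathcal M^s_n)$ comes from $\mathcal M^{s-1}$. ∎

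The first consequence is a form of Scorichenko's theorem on stable $K$-theory [FP03].

**Proposition 6.3.** *The spectrum $(\mathbb T_\circ^{a,b}\wedge\check{\mathbb T}_\circ^{a',b'})_{h\mathcal A}$ is zero unless $(a,b)=(a',b')$. In that case the complete contractions $\mathbb T^{a,b}\wedge\check{\mathbb T}^{a,b}\to R$ identify it with the bimodule $R$.*

*Proof.* Let $\mathcal C$ be $\mathbb Z$-modules, $Y=\Sigma Q$, and $\Theta(X)=\Omega^\infty(\Sigma^{-1}P\otimes X)$. Proposition 6.2 gives a homology equivalence
$$U(P,Q)_{h\Gamma}\to U(0,Q)_{h\Gamma}\times\Omega^\infty(P\otimes Q),$$
whose second component is $\mu$. Taking $Q=0$ and applying the inverse transpose shows that $U(0,Q)_{h\Gamma}\to B\Gamma$ is a homology equivalence for every $Q$. By the comparison principle over $B\Gamma^+$, the map
$$\mu\colon U(P,Q)_{h\mathcal A}\to\Omega^\infty(P\otimes Q)$$
is a homology equivalence.

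Apply this to $U(P,Q)\times\check U(P',Q')=U(P\oplus Q',Q\oplus P')$, and take fibres over $\Omega^\infty(P\otimes Q\oplus P'\otimes Q')$. We obtain a natural homology equivalence
$$\big(U_\circ(P,Q)\times\check U_\circ(P',Q')\big)_{h\mathcal A}\to\Omega^\infty(P\otimes P'\ \oplus\ Q\otimes Q').$$
Now differentiate in all four variables. By (5.1), the right side gives one copy of $\mathbb Z^{\wedge(a+b)}$ for each pair of bijections, between the $P$- and $P'$-legs and between the $Q$- and $Q'$-legs. ∎

**Corollary 6.4.** *If $a'<a$, then every map from $T_\circ^{a,b}$ to a subquotient of $T^{a',b'}\otimes A$ is zero.*

*Proof.* Call a monomial *generic* if its indices are distinct. By Proposition 6.3, the coinvariants of the tensor product of $T_\circ^{a,b}$ with any traceless module are generated by pairs of generic monomials. So by Corollary 5.3, generic monomials generate $T_\circ^{a,b}$.

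Let $y$ be a generic monomial with vector factors $e_1,\dots,e_a$, and let $y_1,\dots,y_a$ be distant basis vectors. The operator $\prod_{i=1}^a(t_{y_i,e_i^*}-1)$ sends $y$ to a translate of $y$. It kills every element of $T^{a',b'}\otimes A$ that does not involve the $y_i$. So the image of $y$ is zero. ∎

**Theorem 6.5.** *There is an equivalence of $R_{a,b}$-modules*
$$\delta_{a,b}\Sigma^\infty_+\mathcal I\simeq\Sigma^\infty_+\mathcal F\wedge\bigvee_x\ \bigwedge_{\text{trees }\tau\text{ of }x}\partial_\tau .$$
*Here $x$ runs over all forests on the given legs, and*
$$\partial_{o_k}=(\Sigma\mathbb Z)^{\wedge k},\qquad\partial_{c_1}=J,\qquad\partial_{c_k}=(\Sigma\mathbb Z)^{\wedge k}\wedge\Sigma^{-1}\mathbb Z\quad(k\ge2).$$

*Proof.* Let $\mathcal C$ be pointed spaces. By [RW18, §4], the Becker–Gottlieb transfer of the universal graph gives a homology equivalence, natural in $Y$,
$$\operatorname*{colim}_n\mathrm{Map}_*\Big(\bigvee_nS^1,Y\Big)_{h\mathrm{Aut}(F_n)}\longrightarrow\Omega^\infty_0\Sigma^\infty_+Y\simeq B\mathrm{Aut}(F_\infty)^+\times\Omega^\infty\Sigma^\infty Y .$$
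Pass to the double covers defined by the determinant. The deck transformation acts trivially on the homology of the source, since it can be realized by reversing a distant circle. It acts trivially on the homology of the target, which covers an $H$-space. By the comparison principle, $\mathcal M(Y)\to B\mathrm{SAut}^+\times\Omega^\infty\Sigma^\infty Y$ is a homology equivalence.

Take $Y=\Omega^\infty\Sigma P$ and $\Theta(X)=\Omega^\infty(\Sigma^{-1}Q\wedge X)$. Then $\mathcal M(Y;\Theta)=\check U(P,Q)_{h\mathrm{SAut}}$. Proposition 6.2 gives a natural homology equivalence
$$\check U(P,Q)_{h\mathrm{SAut}}\to B\mathrm{SAut}^+\times\Omega^\infty\Sigma^\infty Y\times\Omega^\infty(\Sigma^{-1}Q\wedge Y).$$
The last component, followed by the map induced by the counit $\mathbb Z\wedge Y\to\Sigma P$, is $\mu$. Take fibres over the simply connected space $B\Gamma^+\times\Omega^\infty(P\otimes Q)$. The result is a natural homology equivalence
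$$(\mathcal I\times\check U_\circ(P,Q))_{h\mathcal A}\to\mathcal F\times\Omega^\infty E(P,Q),\tag{6.1}$$
where
$$E(P,Q)=\Sigma^\infty Y\ \vee\ \Sigma^{-1}Q\otimes\mathrm{fib}(\mathbb Z\wedge Y\to\Sigma P).$$

By (5.1), the $k$-th derivative of $\Sigma^\infty Y$ is $(\Sigma\mathbb Z)^{\wedge k}$. So the nonzero derivatives of $E$ are $\partial_{k,0}E=\partial_{o_k}$ and $\partial_{k,1}E=\partial_{c_k}$, for $k\geq 1$. Apply $\partial_{a,b}\Sigma^\infty_+$ to (6.1), and use (5.1) once more. ∎

## 7. The main theorem

For an $R_{a,b}$-module $N$, define local systems
$$L_{a,b}(N)=N\wedge_R\mathbb T_\circ^{a,b},\qquad\rho_{a,b}(N)=\mathrm{Map}_R(\check{\mathbb T}_\circ^{a,b},N).$$
The functor $\rho_{a,b}$ is right adjoint to $\delta_{a,b}$. By Proposition 6.3, $\delta_{a',b'}L_{a,b}$ is the identity if $(a',b')=(a,b)$, and is zero otherwise. In particular, there is a natural map $L_{a,b}\to\rho_{a,b}$. We construct the tower by lifting the unit $C\to\rho\delta C$ to $L\delta C$. The argument is modelled on the use of norm maps in Goodwillie calculus by McCarthy and Kuhn [Ku04].

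Fix $d\geq0$ and a bounded below local system $C$ with $\delta_{a,b}C=0$ for $a+b<d$. Call a local system $Z$ *negligible* if the mapping spectrum $\mathrm{Map}(C,Z)$ is zero. Negligible systems are closed under shifts, extensions and limits. Since $C$ is bounded below, a system whose homotopy groups are negligible is negligible.

Let $B$ be a functor from pairs of finitely generated free abelian groups to spectra. It gives two local systems
$$B_\infty=\operatorname*{colim}_{H\subset(V,V^*)}B(H),\qquad\widehat B=\lim_{H\subset(V^*,V)}B(H^*),$$
and a map $B_\infty\to\widehat B$. Both can be calculated on the coordinate sublattices, where the transition maps split. So both constructions commute with homotopy groups, and the map is injective on homotopy groups.

**Lemma 7.1.** *If $B$ has degree less than $d$, then $B_\infty$ and $\widehat B$ are negligible. If $B$ has degree at most $d$, then $\widehat B/B_\infty$ is negligible.*

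*Proof.* We may assume that $B$ takes values in abelian groups.

First let $B=T^{a,b}\otimes A$, and put $e=a+b$. If $e<d$, then Proposition 5.2(1) and induction give $(C\wedge\check{\mathbb T}^{a,b})_{h\mathcal A}=0$. Base change along $\mathbb Z^{\wedge e}\to\mathbb Z$ gives $(C\wedge T^{b,a})_{h\mathcal A}=0$. Hence $\widehat B=\mathrm{Hom}(T^{b,a},A)$ is negligible.

For any $e$, the module $\widehat B$ consists of all functions $\mathbb N^e\to A$. Let $\widehat B^j$ consist of the functions for which there is a finite set $S$ such that every tuple in the support has at least $j$ entries in $S$. These are $\Gamma$-submodules, with $\widehat B^0=\widehat B$ and $\widehat B^e=B_\infty$. Fixing $j$ entries and letting the others be large gives an isomorphism
$$\widehat B^j/\widehat B^{j+1}\cong\bigoplus T^{a',b'}\otimes\operatorname*{colim}_S A^{(\mathbb N\setminus S)^{e-j}}.$$
The sum is over the sets of $j$ legs, and $(a',b')$ is the type of such a set. The group $\Gamma$ acts trivially on the colimit. Induction on $e$ now proves the lemma for $B=T^{a,b}\otimes A$.

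For general $B$ we use induction on its degree $e$. Let $\Psi$ be one of the three exact functors in the statement. The diagonal induces a map from $B$ to the functor $H\mapsto\mathrm{cr}_eB(H,\dots,H)$. The target is a sum of functors $T^{a,b}\otimes A$ with $a+b=e$. The map is injective on $e$-th cross-effects, so its kernel has lower degree. Let $B'$ be its cokernel, which has degree at most $e$. Then
$$\mathrm{Map}(C,\Psi B)\simeq\Sigma^{-1}\mathrm{Map}(C,\Psi B').$$
These mapping spectra are bounded above, with a bound depending only on $C$. Iterating the equivalence shows that they vanish. ∎

**Proposition 7.2.** *If $a+b=d$, then the cofibre of $L_{a,b}(N)\to\rho_{a,b}(N)$ is negligible.*

*Proof.* For a pair $H=(H_1,H_2)$, put $\mathbb T[H]=H_1^{\wedge a}\wedge H_2^{\wedge b}$. Define
$$B_1(H)=N\wedge_R\mathbb T[H],\qquad B_2(H)=\mathrm{Map}_R(\mathbb T[H^*],N).$$
Both functors have degree at most $d$, and complete contraction gives a map $B_1\to B_2$. The $d$-th cross-effects of $\mathbb T[H]$ and $\mathbb T[H^*]$ are finite free $R$-modules, which are dual under this pairing. So the map is an equivalence on $d$-th cross-effects, and its cofibre has degree less than $d$.

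The map in the statement factors as
$$L_{a,b}(N)\to(B_1)_\infty\to(B_2)_\infty\to\widehat B_2\to\rho_{a,b}(N).$$
The middle two maps have negligible cofibres by Lemma 7.1. So do the outer two, by the same lemma and Proposition 5.2(1). ∎

**Theorem 7.3.** *Let $C$ be any bounded below local system of spectra with polynomial homotopy groups. There is a tower $\{\mathsf P_dC\}$ under $C$, with $\mathsf P_{-1}C=0$, whose $d$-th layer is*
$$\bigvee_{a+b=d}\delta_{a,b}C\wedge_R\mathbb T_\circ^{a,b}.$$
*If $\delta_{a,b}C$ is $c$-connective whenever $a+b>d$, then the fibre of $C\to\mathsf P_dC$ is $c$-connective.*

*Proof.* We construct $\cdots\to C^1\to C^0=C$ such that $\delta_{a,b}C^d$ is zero for $a+b<d$ and maps by an equivalence to $\delta_{a,b}C$ otherwise. Given $C^d$, Proposition 7.2 lifts the units of the adjunctions to a map
$$C^d\to\bigvee_{a+b=d}L_{a,b}(\delta_{a,b}C).$$
This map is an equivalence on derivatives of order $d$, and all other derivatives of the target vanish. Let $C^{d+1}$ be its fibre, which is again bounded below. Put $\mathsf P_dC=C/C^{d+1}$.

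By Proposition 5.2(1), $L_{a,b}(N)$ is built from finitely many systems $B_\infty$ with $B$ of finite degree. The homotopy groups of such a system are smooth of finite degree. Hence each $C^d$ has polynomial homotopy groups.

Let $\pi_j$ be the lowest nonzero homotopy group of $C^{d+1}$. By Corollary 5.3, $\pi_j\delta_{a,b}C^{d+1}\ne0$ for some $(a,b)$. Necessarily $a+b>d$, and so $j\ge c$. ∎

*Proof of Theorem 1.* By Remark 4.4 and the Atiyah–Hirzebruch spectral sequence, $\Sigma^\infty_+\mathcal I$ has polynomial homotopy groups. Apply Theorem 7.3, and substitute the derivatives from Theorem 6.5. The orbit of a forest $x$ under $\Sigma_a\times\Sigma_b$ contributes $\Sigma^\infty_+\mathcal F\wedge D(x)$.

The spectra $\partial_{o_k}$, $\partial_{c_k}$ (for $k\geq2$) and $J$ are respectively $k$-connective, $(k-1)$-connective and $2$-connective. In each case the connectivity is at least one third of the number of legs. This proves the estimate in (2). ∎

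# Part 2. Calculations

## 8. Homology of the layers

In this section and the next, $p$ is an odd prime and everything is localized at $p$.

The homology of $\mathbb Z^{\wedge d}$ is $\mathbb Z_{(p)}$ in degree $0$, vanishes in degrees $1,\dots,2p-3$, and is $\mathbb F_p^d$ in degree $2p-2$. The first nonzero homotopy group of $J$ is $\mathbb F_p$, in degree $2p-2$. So a forest with a strand contributes nothing below degree $w(x)+2p-2$. For reduced $x$, Proposition 5.2(2) gives
$$H_{w(x)+q}(D(x))\cong h_q(x):=H_q(\mathrm{Aut}(x);T_\circ^{a,b}\otimes\mathrm{sgn})\qquad\text{for }q\le2p-3 .$$

Suppose $x$ is reduced, $w(x)\le 2p-3$, and $p$ divides the order of $\mathrm{Aut}(x)$. A tree with $k$ inputs has weight at least $k-1$. It follows that a Sylow $p$-subgroup $C$ has order $p$, and that one of two cases occurs.

* **(A)** The group $C$ permutes $p$ inputs and fixes the other legs. These inputs lie in a single tree, or in $p$ copies of $o_1$. Let $G'\subset\mathrm{Aut}(x)$ be their pointwise stabilizer.
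* **(B)** We have $x=c_2^{\,p}\,x'$, and $C$ permutes the $p$ copies of $c_2$.

**Proposition 8.1.** *Let $x$ be reduced of weight at most $2p-3$. Then $h_0(x)$ modulo torsion is $W^x$. The torsion in $h_*(x)$ is zero except as follows.*

1. *In case (A), for $q\equiv p-2\pmod{2p-2}$, we have $h_q(x)=V/p\otimes(T_\circ^{a-p,b}\otimes\mathrm{sgn})^{G'}$.*
2. *In case (B), for $q\equiv p-2\pmod{2p-2}$, we have $h_q(x)=W^{c_2}/p\otimes W^{x'}$.*
3. *In case (B), for every even $q\ge0$, the torsion of $h_q(x)$ is $V/p\otimes W^{x'}$.*

*Proof.* Write $\widehat H^*$ for the Tate cohomology of $\mathrm{Aut}(x)$ with coefficients in $T_\circ^{a,b}\otimes\mathrm{sgn}$. Then $h_q=\widehat H^{-q-1}$ for $q>0$, and the norm $h_0\to W^x$ has kernel $\widehat H^{-1}$ and cokernel $\widehat H^0$. We may assume that (A) or (B) holds. Then $\widehat H^*$ is the group of invariants of the normalizer of $C$ in the Tate cohomology of $C$ [Br82].

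For a free abelian group $M$, the map $m\mapsto m^{\otimes p}$ identifies $\widehat H^*(C;M^{\otimes p})$ with $\widehat H^*(C;\mathbb Z)\otimes M$. The group $\widehat H^{2i}(C;\mathbb Z)$ is $\mathbb F_p$, on which $\lambda\in\mathbb F_p^\times=\mathrm{Aut}(C)$ acts by $\lambda^{-i}$. The odd groups vanish.

Apply $\widehat H^*(C;-)$ to the resolution (5.2). Only chains of $C$-invariant matchings contribute. An invariant matching consists of a matching of the fixed legs and an invariant matching of the moved legs. The resulting diagram is therefore an external tensor product. By Proposition 5.2(3), the fixed legs contribute just their traceless tensors $T'$.

In case (A) the moved legs cannot be matched. Thus
$$\widehat H^*(C;T_\circ^{a,b})=\widehat H^*(C;\mathbb Z)\otimes V\otimes T'.$$
The normalizer modulo $C$ is $\mathbb F_p^\times\times G'$, and $\lambda$ has sign $\lambda^{(p-1)/2}$. So invariants occur only in degrees congruent to $p-1$ modulo $2p-2$. This gives (1).

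In case (B) the moved legs have $2p$ nonempty invariant matchings, which are pairwise incomparable. Each joins the output of the $i$-th tree to a chosen input of the $(i+j)$-th tree, for a fixed $j\in\mathbb Z/p$. The moved legs therefore contribute the two-term complex
$$T^{2,1}/p\longrightarrow V\otimes\mathbb F_p[\Sigma_2\times\mathbb Z/p],$$
whose components are the two contractions, independently of $j$. Its kernel is $T_\circ^{2,1}/p$. Its cokernel is $V\otimes\mathbb F_p[\Sigma_2\times\mathbb F_p^\times]$. The kernel contributes to even Tate cohomology, and the cokernel to odd Tate cohomology.

The normalizer modulo $C$ is now $\Sigma_2\times\mathbb F_p^\times\times\mathrm{Aut}(x')$. Taking invariants of the kernel gives (2), as before. The cokernel is induced from the trivial subgroup of $\Sigma_2\times\mathbb F_p^\times$. So it contributes $V/p\otimes W^{x'}$ in every odd degree, which gives (3). In both cases $\widehat H^0=0$. ∎

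## 9. $H_k(\mathrm{IA}_n;\mathbb Z_{(p)})$ for $k\le 2p-4$

Let $X$ be the fibre of $B\mathrm{IA}_\infty\to\mathcal F$. It is a local system on $\mathcal A$, and $\mathcal F$ is a constant one. The Serre spectral sequence and induction show that $H_*(X)$ is polynomial. Taking fibres over $\mathcal F$ in (6.1) removes the factor $\mathcal F$ from Theorem 6.5. Theorem 7.3 therefore gives a spectral sequence
$$E^1=\bigoplus_xH_*(D(x))\Longrightarrow H_*(X).\tag{9.1}$$
Its differentials lower the degree by one and raise $|x|$.

A smooth module has a natural involution, given on each element by the matrix $-1\in SL_n(\mathbb Z)$ for large even $n$. It splits the module into an *even* and an *odd* part. A subquotient of $T^{a,b}\otimes A$ has the parity of $a-b$.

**Lemma 9.1.** *For $t\le 2p-4$, the module $H_t(X)$ has a finite filtration with associated graded module*
$$W_t\ \oplus\bigoplus_{j\ge p,\ j\text{ odd}}V/p\otimes W_{t-j}.$$
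*The filtration splits as a filtration of abelian groups.*

*Proof.* By Proposition 8.1, every term of (9.1) in a degree $t\le2p-3$ has the parity of $t$, with one exception. The exception is $h_{p-2}(c_p)=V\otimes V^*/p$, in degree $2p-3$. So only this term can support a differential in this range.

The image of such a differential lies in the torsion of degree $2p-4$, which is a sum of modules $V/p\otimes W_i$ with $i\le p-4$. For large $n$ divisible by $p-1$, a scalar matrix $\lambda\in SL_n(\mathbb F_p)$ fixes a given element of the source. It multiplies a given element of $V/p\otimes W_i$ by $\lambda^{i+1}$. So the differential is zero. Proposition 8.1 now gives the associated graded module.

For the splitting, let $M^d\subset H_t(X)$ be the part coming from forests of size at least $d$. We use downward induction on $d$. The group $M^d/M^{d+1}$ is the sum of a free $\mathbb Z_{(p)}$-module and an $\mathbb F_p$-vector space. The obstruction to splitting it off is an equivariant map from its torsion to $M^{d+1}/p$. This torsion has degree at most $d-3p+1$. By induction, $M^{d+1}/p$ is filtered by submodules of modules $T^{a,b}/p$ with $a+b>d-3p+1$. The obstruction vanishes by Lemma 3.2. ∎

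Next we consider the Serre spectral sequence
$$E^2_{s,t}=H_s(\mathcal F;H_t(X;A))\Longrightarrow H_{s+t}(\mathrm{IA}_\infty;A).\tag{9.2}$$

**Lemma 9.2.** *The image of $H_s(\mathrm{IA}_\infty;H_t(X;A))$ in $E^2_{s,t}$ consists of permanent cycles.*

*Proof.* Block sum makes $\coprod B\mathrm{Aut}(F_n)\to\coprod BGL_n(\mathbb Z)$ a map of $E_\infty$-spaces, and $\mathcal F$ is the fibre of its group completion. So the maps $B\mathrm{IA}_n\to\mathcal F$ take block sum to addition. Let $X_n$ be their fibres. Block sum gives a map $X_n\times B\mathrm{IA}_m\to B\mathrm{IA}_\infty$. It covers $B\mathrm{IA}_m\to\mathcal F$ and restricts to $X_n\to X$ on fibres. The Serre spectral sequence of a product collapses at $E^2$. Now let $m$ and $n$ grow. ∎

*Proof of Theorem 3.* We prove by induction on $s\le2p-3$ that column $s$ of (9.2) consists of permanent cycles, for every $A$. By Lemma 9.2, it suffices to prove this for $E^2_{s,0}$, for every $A$.

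A differential on $E_{s,0}$ has target $H_{s-r}(\mathcal F;H_{r-1}(X;A))$, since by induction this group has not been affected by earlier differentials. Lemma 9.1 and the universal coefficient theorem filter the target by modules $W^x\otimes A'$ with $x$ nonempty, and $V\otimes W^{x'}\otimes A'$. Each $W^x$ is a pure subgroup of a tensor module. So all these modules embed in modules $T^{a,b}\otimes A'$ with $a+b>0$, and they have no invariants by Lemma 3.2. The action on $E_{s,0}$ is trivial, so the differential vanishes.

Thus (9.2) collapses in total degrees at most $2p-4$. Combine this with Lemma 9.1 and Remark 4.4. ∎

## 10. Torsion in the homology of $\mathrm{IA}_n$

We now prove Theorem 4. The facts about $K_*(\mathbb Z)$ that we use can be found in [We13, VI.10].

To prove part (1), it suffices to find torsion in the lowest degree claimed. Indeed, suppose $z\in H_k(\mathrm{IA}_n)$ has order $p$, and $n$ is large. Let $\varphi$ be the automorphism that conjugates one new generator by another. Some coordinate $\alpha\in H^1(\mathrm{IA}_\infty)$ of the Johnson homomorphism vanishes on $\mathrm{IA}_n$ and takes the value $1$ on $\varphi$. Then $\alpha\cap(z\times\varphi)=\pm z$. So $z\times\varphi$ has order $p$ in $H_{k+1}(\mathrm{IA}_\infty)$.

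### 10.1. Primes greater than three

For $p\ge5$ we have $p\le2p-4$. By Lemma 9.1 and the collapse of (9.2),
$$V/p\subset H_p(X)_{(p)}\subset H_p(\mathrm{IA}_\infty)_{(p)}.$$
This proves part (1) for these primes.

Suppose $p$ is odd and regular. For $0<i<2p-3$, the group $K_i(\mathbb Z)_{(p)}$ is $\mathbb Z_{(p)}$ when $i=5,9,13,\dots$, and is zero otherwise. Also $\pi_2\mathcal F=\mathbb Z/2$. Hence $H_s(\mathcal F;\mathbb Z_{(p)})$ is torsion-free for $s<p$, and also for $s=p$ when $p\geq5$. Part (2) now follows from Theorem 3.

**Example 10.1.** Localize at $691$. The first torsion in $K_*(\mathbb Z)$ is $K_{22}(\mathbb Z)=\mathbb Z/691$. So $H_{21}(\mathcal F)=\mathbb Z/691$, and the lower homology of $\mathcal F$ is free and lies in degrees divisible by $4$. By Theorem 3, the odd part of $H_{21}(\mathrm{IA}_\infty)$ is torsion-free, and the even part is $\mathbb Z/691$.

### 10.2. The prime three

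Localize at $3$. Degree $4$ is outside the range of Theorem 3, and we have to take account of strands and of the higher homology of $\mathbb T_\circ^{a,b}$. We compare sizes in the odd part of (9.1).

For a subquotient $M$ of $T^{a,b}\otimes A$ with $A$ finite, let $\ell(M)$ be the length, as an abelian group, of the corresponding subquotient in rank $n$. We regard it as a function of $n\gg0$. By Remark 4.4 it depends only on the isomorphism class of $M$, and it is additive. We ignore terms of order $O(n^2)$.

Put $N=(T_\circ^{3,2}\otimes\mathrm{sgn})_{\Sigma_2}/3$, where $\Sigma_2$ exchanges two inputs. By Proposition 8.1, the odd terms of degree $4$ are as follows.

| Forest | Term | Length |
|---|---|---|
| $c_3c_2$ | $V/3\otimes(T_\circ^{2,2}\otimes\mathrm{sgn})^{\Sigma_2}$ | $\ell(N)+n^3$ |
| $c_3o_1$ | $V/3\otimes T_\circ^{1,1}$ | $n^3$ |
| $c_4$ | $V/3\otimes T_\circ^{1,1}$ | $n^3$ |
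| $c_2^3$ | $W^{c_2}/3$ | $n^3/2$ |
| $o_3$, $o_1^3$ | $V/3$ | $0$ |

In the first row we used the exact sequence
$$0\to T_\circ^{3,2}\to V\otimes T_\circ^{2,2}\to(T_\circ^{2,1})^{\oplus2}\to0,$$
whose surjectivity follows by inserting a new index.

The odd terms of degree $5$ include the groups $h_0(x)$ with $w(x)=5$. These are quotients of modules $T_\circ^{a,b}$ with $a\ge5$. By Corollary 6.4 they support no differentials into the terms above. The remaining odd terms of degree $5$ are as follows.

| Forest | Term | Length |
|---|---|---|
| $c_1c_2$ | $N$ | $\ell(N)$ |
| $c_1o_1$ | $T_\circ^{2,1}/3$ | $n^3$ |
| $c_2$ | a submodule of $(\mathbb F_3^3\otimes T^{2,1}\otimes\mathrm{sgn})_{\Sigma_2}$ | at most $3n^3/2$ |
| $o_1$, $c_2^3$ | $V/3$ | $0$ |

The only odd torsion in degree $3$ is one copy of $V/3$. So the odd part of $E^\infty$ in degree $4$ is torsion, and its length is at least
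$$\big(\ell(N)+\tfrac72n^3\big)-\big(\ell(N)+\tfrac52n^3\big)=n^3 .$$

We pass to $\mathrm{IA}_\infty$ by (9.2). The map $\pi_3\mathbb S\to K_3(\mathbb Z)$ is an isomorphism at $3$, and $K_4(\mathbb Z)$, $K_5(\mathbb Z)$, $K_6(\mathbb Z)$ are $0$, $\mathbb Z$, $0$. So the reduced homology of $\mathcal F$ through degree $5$ is $\mathbb Z_{(3)}$, generated by a class $f$ of degree $4$. The only differential into $H_4(X)$ is therefore
$$d^4\colon f\otimes H_1(X)\to H_4(X).$$

The class $d^4f\in H_3(X)$ is invariant. The only even term of (9.1) in degree $3$ is $V\otimes V^*/3$, so $3\,d^4f=0$. Thus $3f$ lifts to $H_4(\mathrm{IA}_\infty)$. By Lemma 9.2, $d^4$ kills $3f\otimes H_1(X)$. Its image is therefore a quotient of $H_1(X)/3$, which has length $n^3/2$.

It follows that the cokernel of $d^4$ has a nonzero odd part, and this odd part is torsion. The cokernel embeds in $H_4(\mathrm{IA}_\infty)$. This proves part (1) for $p=3$.

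### 10.3. The prime two

Let $n$ be large, and put $H=H_1(\mathrm{IA}_n)$. Since $\pi_2\mathcal F=\mathbb Z/2$, Theorems 2 and 3 show that $H_2(\mathrm{IA}_n)$ is finitely generated, has no odd torsion, and has the same rank as $W_2(n)$.

Let $K$ and $\mathcal R$ be the kernel and image of $H_2(\mathrm{IA}_n)\to\Lambda^2H$. The rank of $\mathcal R$ is at least that of $W_2(n)$, by [Pe05] or [Kat22, Theorem 6.1]. So $K$ is the torsion subgroup of $H_2(\mathrm{IA}_n)$. We detect elements of $K$ by cubic relations.

Write $\mathrm{IA}_n=\Phi/\mathcal N$, where $\Phi$ is free on the Magnus generators. These map to a basis of $H$, so $\mathcal N\subset\gamma_2\Phi$, where $\gamma_*$ is the lower central series. Hopf's formula gives $K=(\mathcal N\cap\gamma_3\Phi)/[\Phi,\mathcal N]$. Hence $K$ surjects onto the kernel of
$$\mathrm{Lie}_3(H)/[\mathcal R,H]\longrightarrow\gamma_3\mathrm{IA}_n/\gamma_4\mathrm{IA}_n.\tag{10.1}$$

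Let $\mathcal L'$ be the free quasi-Lie ring on $\mathbb Z^n$, in which $[v,v]=0$ is replaced by antisymmetry. Levine [Le06] showed that the map from $\mathcal L'$ to the free Lie ring is bijective in odd degrees. In degree $2j$ its kernel is $\mathrm{Lie}_j(\mathbb Z^n)/2$, embedded by $w\mapsto[w,w]$.

The squares of degree $2$ are central and are killed by all derivations. Let $\mathcal L$ be the quotient of $\mathcal L'$ by these squares. Its derivations of degree $j$ form the group $\mathrm{Hom}(\mathbb Z^n,\mathcal L_{j+1})$. For $j\le2$ they agree with the derivations of the free Lie ring. The second Johnson homomorphism therefore shows that the bracket of derivations kills $\mathcal R$. We obtain a map
$$\kappa\colon\mathrm{Lie}_3(H)/[\mathcal R,H]\to\mathrm{Hom}(\mathbb Z^n,\mathcal L'_4).$$

Choose distinct generators $x,y,z,a,b$ of $F_n$, and put
$$\xi=\big[\,a^*\otimes[y,z],\ [\,b^*\otimes[y,z],\ x^*\otimes[a,b]\,]\,\big].$$
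Then $\kappa(\xi)=x^*\otimes[[y,z],[y,z]]$, which has order $2$.

We claim that $\xi$ is in the kernel of (10.1). Let $F'$ be the free group on the generators other than $x$. For $w\in F'$, let $m_w$ be the automorphism $x\mapsto xw$. For $\varphi\in\mathrm{Aut}(F')$ we have $[\varphi,m_w]=m_{\varphi(w)w^{-1}}$. Taking $\varphi$ inner shows, by induction on $j$, that $m_w\in\gamma_j\mathrm{IA}_n$ whenever $w\in\gamma_{j+1}F'$.

The same formula shows that the image of $\xi$ is represented by $m_w$, where $w\in\gamma_4F'$ has leading term $[[y,z],[y,z]]$. This term is zero in the free Lie ring. So $w\in\gamma_5F'$ and $m_w\in\gamma_4\mathrm{IA}_n$, which proves the claim.

As $x$ and the unordered pair $\{y,z\}$ vary, the elements $\kappa(\xi)$ are linearly independent over $\mathbb F_2$. So $K$ needs at least $n(n-1)(n-2)/2$ generators. This proves part (3), and part (1) for $p=2$, and completes the proof of Theorem 4. ∎
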